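\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\makeatletter
\let\c@equation=\c@subsection
\makeatother
\renewcommand{\theequation}{\thesubsection}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sg}{\mathbb{S}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CV}{\mathcal{V}}
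\newcommand{\CX}{\mathcal{X}}
\newcommand{\FF}{\mathsf{F}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\Lot}{\otimes^{\mathbb{L}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{The third term in the count of cubic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Let $K$ be the function field of the projective line over $\F_q$, where $q$
is prime to $6$. The discriminant of a cubic extension $L$ of $K$ is a
divisor of even degree $2\nu(L)$. Summing over isomorphism classes of cubic
field extensions, we set
$$
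\CN(d) = \sum_{\nu(L)=d} \frac{1}{|\Aut(L/K)|} , \qquad X=q^{2d} .
$$
We determine $\CN(d)$, for large fixed $q$, with an error which is smaller
than $X^{1/2}$ by a power of $X$. It follows that the number of cubic
extensions, counted without weights, has a third main term.

Over $\Q$, the leading term in the count of cubic fields is due to Davenport
and Heilbronn \cite{DH}. A second term, of order $X^{5/6}$, was conjectured
by Datskovsky and Wright \cite{DW3} and by Roberts \cite{Roberts}, and
established in \cite{BST} and \cite{TT}; Bhargava, Taniguchi and Thorne
\cite{BTT} reduced the error to $O(X^{2/3+\epsilon})$. Over $K$, the
corresponding two terms are $c_1X-c_2(d)X^{5/6}$, where
$$
c_1=(1+q^{-1})(1-q^{-3}) , \qquad
c_2(d) = (1-q^{-2}) \cdot \begin{cases}
1+q^{-1} , & d\equiv0 \pmod 3 , \\
q^{1/3}(1+q^{-1}) , & d\equiv1 \pmod 3 , \\
q^{-1/3} , & d\equiv2 \pmod 3 .
\end{cases}
$$
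Following work of Zhao \cite{Zhao}, this was proved by Kural \cite{Kural}
with error $O(X^{3/4+\epsilon})$, and by Ahlquist \cite{Ahlquist1} with error
$O(X^{2/3+\epsilon})$. Ahlquist \cite{Ahlquist2} has recently obtained the
error $O(X^{1/2+\epsilon})$.

The exponent $1/2$ is the one suggested by numerical work over $\Q$ (see
\cite{CFLS}). It is also the exponent with which the cyclic cubic fields
grow. Thus, these results do not decide whether there is a further term of
order $X^{1/2}$, nor with what weight the cyclic fields should be counted.
The following theorem answers both questions when $q$ is large.

\begin{theorem*}
There is an absolute constant $q_0$ such that if $q\ge q_0$ is prime to $6$,
then
$$
\CN(d) = c_1X - c_2(d)X^{5/6} + O_q\bigl(X^{1/2-1/200}\bigr) .
$$
\end{theorem*}

For such $q$, the number of isomorphism classes of cubic extensions with
$\nu(L)=d$ is
$$
c_1X - c_2(d)X^{5/6} + \tfrac23\,c_3(d)X^{1/2}
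+ O_q\bigl(X^{1/2-1/200}\bigr) ,
$$
and the number of non-Galois extensions is given by the same formula with
$-\frac13$ in place of $\frac23$. If $q\equiv1\pmod3$, then $c_3(d)$ grows
linearly in $d$. If $q\equiv2\pmod3$, it is a positive constant for even $d$
and vanishes for odd $d$. In particular, Ahlquist's exponent is optimal for
the unweighted counts, but not for $\CN(d)$. We obtain no improvement for
small $q$, or over $\Q$.

The sieve for maximal orders expresses $\CN(d)$ in terms of sums $S(N,m)$,
with $N+m$ close to $d$. These run over cubic orders whose discriminant has
degree $2N$ and over reduced divisors of degree $m$, the latter weighted by
the M\"obius function. Up to factors $C^{N+m}$, with $C$ independent of $q$,
the Riemann hypothesis for curves bounds $S(N,m)$ by $q^{2N+m/2}$. Combined
with Poisson summation, it also bounds $S(N,m)$, less an explicit main term,
by $q^{3m/2}$. These two bounds meet at $m=2N$, where both equal $X^{1/2}$.
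To do better, we need cancellation in the sum over orders and in the sum over
divisors at the same time.

We deduce this cancellation from a vanishing theorem for the homology of
Hurwitz spaces with coefficients in the $m$th symmetric power of the first
homology of the cover. The range of vanishing grows linearly, even when $m$
exceeds the number of branch points. For hyperelliptic curves, results of
this kind are due to Bergstr\"om, Diaconu, Petersen and Westerland
\cite{BDPW} and to Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}.

Section 1 assembles all of the symmetric powers into one braided vector
space, and proves homological stability for it by the method of Ellenberg,
Venkatesh and Westerland \cite{EVW}. In Section 2, we prove the vanishing
theorem. Here we use an argument of Landesman and Levy \cite{LL}, together
with Getzler's stratification of a Cartesian power by configuration spaces
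\cite{Getzler}.

Sections 3 and 4 contain the two estimates for $S(N,m)$, and Section 5
combines them. In Section 6, we count the cyclic fields and obtain the third
term.

Throughout, $C$ denotes an absolute constant, which may change from line to
line. The constants implied by $O$ and $\ll$ may depend on $q$, unless we say
otherwise.

\section{Braided vector spaces}

\subsection{The Fox--Neuwirth complex}
Let $\CV$ be a braided vector space over $\Q$, possibly of infinite
dimension, so that the braid group $B_r$ acts on $\CV^{\ot r}$. For
$I\subset\{1,\dots,r\}$, let $\beta_I$ be the shortest positive braid which
carries the strands in $I$ to the front, and let $\ell(I)$ be its length. We
write $\beta_Ix=x_I'\ot x_I''$, with $x_I'\in\CV^{\ot|I|}$ and a summation
understood.

Let $\bA$ be the tensor algebra on $\bigoplus_{r\ge1}\CV^{\ot r}$. Give the
generator $[x]$, $x\in\CV^{\ot r}$, degree $r-1$, and define a differential
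by
$$
\partial[x] = \sum_{0<|I|<r} (-1)^{|I|+\ell(I)} \, [x_I']\,[x_I''] .
$$
This is the sum of the Fox--Neuwirth complexes of the braid groups (see
Salvetti \cite{Salvetti} and Ellenberg, Tran and Westerland \cite{ETW}). We
have
$$
H_\bullet(\bA) = \bigoplus_{r\ge0} H_\bullet(B_r,\CV^{\ot r}) ,
$$
with the product induced by the inclusions $B_r\times B_s\subset B_{r+s}$.
Let $A=H_0(\bA)$.

Since $\bA$ is free as an algebra, the derived tensor product of a right
$\bA$-module $P$ and a left $\bA$-module $Y$ is the twisted tensor product
\begin{equation} \label{twisted}
P\Lot_\bA Y = P\ot\T\ot Y , \qquad \T=\bigoplus_{r\ge0}\CV^{\ot r} ,
\end{equation}
with $\CV^{\ot r}$ in degree $r$. Besides the differentials of $P$ and $Y$,
the boundary of $p\ot x\ot y$ contains the terms
$\pm(-1)^{\ell(I)}p[x_I']\ot x_I''\ot y$ for $|I|>0$, and
$\pm(-1)^{\ell(I)}p\ot x_I'\ot[x_I'']y$ for $|I|<r$. The signs $\pm$ depend
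only on $|I|$ and on the degrees.

\subsection{Words}
Let $G$ be $\Sg_2$ or $\Sg_3$, and let $\rho$ be its reflection
representation, of dimension $1$ or $2$. A \textbf{type} is a pair
$(c,\theta)$, where $c$ is a conjugacy class of $G$ and $\theta$ is a
finite-dimensional representation of $G$ over $\Q$, equal to the trivial
representation $\Q$ unless $c=\{1\}$. The type has \textbf{mean zero} if
$\theta^G=0$.

Fix types $(c_j,\theta_j)$ for $1\le j\le k$. Let $c_*$ be the class of
transpositions, and let $\theta_*=\Q$. A \textbf{letter} is a pair $(j,g)$,
consisting of a colour $j\in\{*,1,\dots,k\}$ and a monodromy $g\in c_j$. We
abbreviate $(*,\tau)$ to $\tau$. The \textbf{size} of a word is its number of
letters of colour $*$. Let
$$
\CV = \bigoplus_{(j,g)} \theta_j\ot\Sym(M_{j,g}) , \qquad
M_{j,g} = \begin{cases} \rho/\rho^g , & j=* , \\ \rho , & j\ne* .
\end{cases}
$$
The braiding replaces the word $(i,g)(j,h)$ by $(j,ghg^{-1})(i,g)$. It acts
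on $\theta_i\ot\theta_j$ by $a\ot b\mapsto gb\ot a$, and on the symmetric
algebras by the linear isomorphism
\begin{equation} \label{Fox}
M_{i,g}\oplus M_{j,h} \longrightarrow M_{j,ghg^{-1}}\oplus M_{i,g} , \qquad
(v,w) \longmapsto \bigl( gw , v+(1-h)w \bigr) .
\end{equation}
It commutes with the action of $G$ on $\CV$, and preserves the polynomial
degree. Let $\CV^0$ be the braided subspace of polynomial degree $0$.

These formulas have the following meaning. A word with monodromies
$g_1,\dots,g_r$ defines a local system with fibre $\rho$ on the plane with
$r$ punctures. Its first homology, relative to a base point near infinity, is
$\rho^{\oplus r}$, and \eqref{Fox} is the action of a half twist, calculated
by Fox calculus. Replacing $\rho$ by $\rho/\rho^g$ amounts to filling in the
points of the cover above a puncture. The boundary map
$$
\bigoplus_{i=1}^r M_{j_i,g_i} \longrightarrow \rho , \qquad
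(v_i) \longmapsto \sum_{i=1}^r(g_i-1)v_i ,
$$
is invariant under braids, and is onto if the $g_i$ generate $G$. We denote
its kernel by $\VV$.

Let $\bA^s\subset\bA$ be the ideal spanned by the words whose monodromies
generate $G$. For a transposition $\tau$, let $\bA_\tau$ be the subalgebra
spanned by the words whose monodromies lie in $\{1,\tau\}$. Both are direct
summands of $\bA$ as complexes, and the projection $\bA\to\bA_\tau$ is a map
of algebras. Identify $\tau$ with the element $1\in\Sym(M_{*,\tau})$, and set
$$
U_\tau=[\tau][\tau] , \qquad U=\sum_{\tau\in c_*}U_\tau .
$$

\begin{lemma} \label{central}
\textup{(i)} The element $U$ is central in $H_\bullet(\bA)$. If $\CV$ is
replaced by $\CV^0$, each $U_\tau$ is central.

\textup{(ii)} If $G=\Sg_3$, with transpositions $a$, $b$ and $c$, then
$U_aU_b=U_aU_c=U_bU_c$ in $A$.

\textup{(iii)} An element of $A$ of size at least $11$ is divisible by $U$.
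\end{lemma}
\begin{proof}
Let $v$ lie in the summand of $\CV$ belonging to a letter of monodromy $g$.
Moving $v$ to the right across two strands takes $v\ot\tau\ot\tau$ to
$g\tau g^{-1}\ot g\tau g^{-1}\ot v$. If $v\in\CV^0$, moving the pair to the
right across $v$ takes $\tau\ot\tau\ot v$ to $v\ot\tau\ot\tau$. Since inner
automorphisms act trivially on group homology, (i) follows. We also see that
in $A$,
\begin{equation} \label{conjugate}
vU_\tau = vU_{g\tau g^{-1}} \qquad\text{for $v\in\CV^0$ of monodromy $g$} ,
\end{equation}
which gives (ii).

On the word $\tau\tau\tau$, the group $B_3$ acts on $\Sym(\Q^3)$, its
generators acting on adjacent coordinates by $(v,w)\mapsto(-w,v+2w)$. It
fixes the vector $(1,-1,1)$, and acts on the plane $v_1+v_2+v_3=0$ through
$\mathrm{SL}_2(\Z)$. The positive symmetric powers of this plane have no
coinvariants. Hence the coinvariants of $\Sym(\Q^3)$ are spanned by the
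powers of the first basis vector, and so lie in $AU_\tau$.

A word of size at least $7$ contains the same letter $\tau$ three times. We
may move these three letters to the end of the word without changing their
monodromy. Thus, the elements of $A$ of size at least $7$ lie in
$\sum_\tau AU_\tau$, and those of size at least $11$ lie in the left ideal
generated by the cubic monomials in the $U_\tau$. This proves (iii) for
$\Sg_2$. For $\Sg_3$, part (ii) shows that each cubic monomial equals
$U_aU_bU_c$ or some $U_\tau^3$, and that
$$
U_aU_bU=3U_aU_bU_c , \qquad U_\tau^2U=U_\tau^3+2U_aU_bU_c . \qedhere
$$
\end{proof}

Consider the words of size $n$ which contain exactly one letter of each
colour $1,\dots,k$, and whose monodromies generate $G$. Let $W^m_n$ be the
direct sum, over these words, of the spaces
$\theta_1\ot\dots\ot\theta_k\ot\Sym^m\VV$. It is a representation of
$B_{n+k}$.

The following proof adapts the stability argument of \cite{EVW}; for the use
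of the mapping cone, see Randal-Williams \cite{RW}. The point is that the
range does not depend on $m$ or $k$.

\begin{proposition} \label{stability}
Multiplication by $U$ induces an isomorphism
$$
H_i(B_{n+k},W_n^m) \longrightarrow H_i(B_{n+k+2},W_{n+2}^m)
$$
for $n\ge14(i+5)$.
\end{proposition}
\begin{proof}
Let $\bN$ be the cone of left multiplication by $U$ on $\bA$, graded by size
so that the map $\bA\to\bN$ preserves size. It is a right $\bA$-module. Its
homology $N_p$ is an extension of the kernel of $U$ on $H_{p-1}(\bA)$ by the
cokernel of $U$ on $H_p(\bA)$. By Lemma \ref{central}, $N_p$ is annihilated
by $U^2$, and hence by all elements of $A$ of size at least $13$.

We claim that $N_p$ vanishes in size greater than $14p+12$. This holds for
$N_0=A/UA$. Filtering \eqref{twisted} by $r$, we obtain a spectral sequence
$$
E^1_{r,p} = N_p\ot\CV^{\ot r} \Longrightarrow H_{r+p}(\bN\Lot_\bA\Q) ,
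$$
whose abutment is concentrated in sizes $0$ and $2$. The space
$E^2_{0,p}=N_p/N_p\CV$ of generators of $N_p$ receives differentials from
subquotients of $N_{p-r+1}\ot\CV^{\ot r}$, $r\ge2$, and emits none. By
induction, it vanishes in size greater than $14p$ when $p\ge1$. The claim
follows.

Parts (i) and (iii) of Lemma \ref{central} pass to the retract $\bA_\tau$, so
the claim also holds for the cone $\bN_\tau$ of $U_\tau$ on $\bA_\tau$. In
positive size, $\bA/\bA^s$ equals $0$ if $G=\Sg_2$, and
$\bigoplus_\tau\bA_\tau$ if $G=\Sg_3$. Hence the $p$th homology of the cone
of $U$ on $\bA^s$ vanishes in size greater than $14(p+1)+12$.

Finally, if $M$ is the sum of the spaces $M_{j,g}$ over the letters of a word
whose monodromies generate $G$, there is an exact Koszul complex
$$
0 \to \Sym^m\VV \to \Sym^mM \to \Sym^{m-1}M\ot\rho \to
\Sym^{m-2}M\ot\Lambda^2\rho \to 0 .
$$
It is compatible with $U$ and with braids, which act trivially on the factors
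$\rho$ and $\Lambda^2\rho$. Thus, with coefficients $W^m_\bullet$, the $p$th
homology of the cone of $U$ vanishes in size greater than $14(p+3)+12$. We
apply this in size $n+2$, with $p=i$ and $p=i+1$.
\end{proof}

\section{The homology of Hurwitz spaces}

\subsection{The action of $G$ on the stable homology}
In this subsection, the complexes $\bA$, $\bA^s$ and $\bA_\tau$ are formed
from $\CV^0$. Lemma \ref{acyclic} and Proposition \ref{trivial} are versions
of results of Landesman and Levy \cite{LL}. We give their argument in the
form which we need.

Let $G=\Sg_3$, fix a transposition $\tau$, and let $\bJ$ be the kernel of
$\bA\to\bA_\tau$. Let $Y=\Q[\tau,\tau^{-1}]$ be the $A$-module of Laurent
polynomials, on which the letter $\tau$ acts by multiplication and all other
letters act by zero.

\begin{lemma} \label{acyclic}
The complex $\bJ\Lot_\bA Y$ is acyclic.
\end{lemma}
\begin{proof}
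Call a letter bad if its monodromy is not in $\{1,\tau\}$, and let
$\T'\subset\T$ be spanned by the words containing a bad letter. The quotient
of $\bA_\tau\Lot_\bA Y$ by its subcomplex $\bA_\tau\ot\T'\ot Y$ is
$\bA_\tau\Lot_{\bA_\tau}Y\simeq Y$. Since also $\bA\Lot_\bA Y\simeq Y$, it
suffices to show that this subcomplex is acyclic.

Write a word of $\T'$ as $w_1\omega\tau^bw_2$, where $\omega$ is the first
bad letter and $w_2$ does not begin with the letter $\tau$. Filter the
complex by the sum of the lengths of $w_1$ and $w_2$. This filtration is
exhaustive and bounded below.

A term of the differential which removes $\omega$ is zero, since $\omega$
remains bad when it is moved to either end. Any other term which removes a
letter of $w_1$ or $w_2$ lowers the filtration. If only letters of $\tau^b$
are moved to the front, they are conjugated by elements outside $\{1,\tau\}$,
which is the centralizer of $\tau$. They become bad, and act by zero on
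$\bA_\tau$.

Apart from the differential of $\bA_\tau$, there remain the $b$ terms which
move a single letter of $\tau^b$ to the back. These are equal up to
alternating signs. Their sum is zero for even $b$, and for odd $b$ it is the
isomorphism
$$
w_1\omega\tau^bw_2\ot y \longmapsto
\pm\,w_1\omega\tau^{b-1}({}^\tau w_2)\ot\tau y .
$$
Thus, the associated graded complex is acyclic.
\end{proof}

\begin{proposition} \label{trivial}
Let $G$ be $\Sg_2$ or $\Sg_3$. For fixed $i$ and large $n$, the group $G$
acts trivially on the summand of $H_i(B_{n+k},W^0_n)$ coming from the words
whose monodromies have product $1$.
\end{proposition}
\begin{proof}
Let $y$ be a class in such a summand. Moving $y$ to the right across $\tau$
gives $y\tau=\tau y$, and moving $\tau$ to the right across $y$ gives
$\tau y=({}^\tau y)\tau$. Hence $yU_\tau$ is fixed by $\tau$. By Proposition
\ref{stability}, this settles the case $G=\Sg_2$. For $G=\Sg_3$, it reduces
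us to showing that the three operators $U_\tau$ agree on
$H_\bullet(\bA^s)[U^{-1}]$.

Let $P=U_aU_b$ and $z=U_\tau^2-P$. By Lemma \ref{central}, $z$ is central,
$zU_\sigma=0$ for $\sigma\ne\tau$, and $z^2=zU^2$. Let $\bJ[z^{-1}]$ be the
colimit of $\bJ$ under left multiplication by $z$. By Lemma \ref{acyclic},
$\bJ[z^{-1}]\Lot_\bA Y$ is acyclic.

Suppose that $\bJ[z^{-1}]$ is not acyclic, and let $H$ be its lowest non-zero
homology group. Then $H\ot_AY=0$. Now $H$ is a module over $A[z^{-1}]$, in
which $U_\tau$ is invertible, and in which the bad letters vanish by
\eqref{conjugate}. Hence $Y$ is the quotient of $A[z^{-1}]$ by the ideal $I$
generated by the letters of colours $1,\dots,k$, and $H=HI$. This is
impossible, since $H$ is graded by the number of letters of these colours.

It follows that $z$ is locally nilpotent on $H_\bullet(\bJ)$, and so on its
submodule $H_\bullet(\bA^s)$. As $z^2=zU^2$, we have $z=0$ on
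$H_\bullet(\bA^s)[U^{-1}]$. On this module, $UU_\tau=U_\tau^2+2P=3P$ is
therefore independent of $\tau$.
\end{proof}

\subsection{Hurwitz stacks} \label{Hurwitz}
Fix types $(c_j,\theta_j)$ for $0\le j\le k$, and let $\FF(\Aff^1,r)$ be the
configuration space of $r$ ordered points in $\Aff^1$. A point of
$\FF(\Aff^1,n+k)/\Sg_n$ consists of $n$ unordered branch points and marked
points $x_1,\dots,x_k$. We set $x_0=\infty$.

Let $\CH_n$ be the stack of geometrically connected $G$-covers of $\PP^1$
with monodromy in $c_*$ at the branch points, with monodromy in $c_j$ at
$x_j$, and unramified elsewhere. It is a Deligne--Mumford stack over
$\Z[1/6]$, proper and \'etale over $\FF(\Aff^1,n+k)/\Sg_n$ (see
\cite{RomagnyWewers}). In this section, we work over $\C$.

If $c_j=\{1\}$, the fibre of the cover at $x_j$ is a $G$-torsor, and
$\theta_j$ gives a local system on $\CH_n$. Let $\Theta$ be the tensor
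product of these local systems.

Let $p:\CX\to\CH_n$ be the family with fibres
$\PP^1\setminus\{x_0,\dots,x_k\}$. The representation $\rho$ gives a local
system on the complement of the branch points in $\CX$; let $\CF$ be its
direct image on $\CX$. Then $R^jp_!\CF=0$ for $j\ne1$, and Poincar\'e duality
on the cover identifies $R^1p_!\CF$ with $\VV$. It follows that
\begin{equation} \label{dictionary}
H_i(\CH_n,\Theta\ot\Sym^m\VV) =
\bigl( H_i(B_{n+k},W^m_n)_{c_0}\ot\theta_0 \bigr)^G ,
\end{equation}
where the subscript selects the words for which the product of the
monodromies lies in $c_0$.

\begin{lemma} \label{constant}
If one of the types has mean zero, then $H_i(\CH_n,\Theta)=0$ for fixed $i$
and large $n$.
\end{lemma}
\begin{proof}
If it is the type at $x_0$, we apply \eqref{dictionary} and Proposition
\ref{trivial}. If it is the type at $x_j$, we first exchange $x_j$ and $x_0$
by the involution $z\mapsto x_j+1/(z-x_j)$ of $\PP^1$.
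\end{proof}

To pass to symmetric powers, we use the stratification of a Cartesian power
by configuration spaces, indexed by set partitions. Getzler \cite{Getzler}
used it to show that the sign-isotypic part of the class of a configuration
space is an exterior power. We apply it to the fibres of $p$, with
coefficients in $\CF$.

\begin{theorem} \label{vanishing}
Let $n\ge14(i+5)$. If $i<m$, or if one of the types has mean zero, then
$$
H_i(\CH_n,\Theta\ot\Sym^m\VV)=0 .
$$
\end{theorem}
\begin{proof}
The map $U$ commutes with $G$ and preserves the product of the monodromies.
By Proposition \ref{stability} and \eqref{dictionary}, we may therefore take
$n$ as large as we please, keeping $i$, $m$ and the types fixed.

Let $\CX^m$ be the $m$th fibre power of $\CX$ over $\CH_n$. By Poincar\'e
duality and the K\"unneth formula, the group in question is the sign-isotypic
part, for the action of $\Sg_m$, of
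\begin{equation} \label{power}
H_c^{2(n+k)-i+m}\bigl(\CX^m,\Theta\ot\CF^{\boxtimes m}\bigr) .
\end{equation}

Stratify $\CX^m$ according to the partition of $\{1,\dots,m\}$ into blocks of
coinciding points, and according to which blocks lie at branch points.
Consider a stratum with $s'$ blocks at branch points and $s$ other blocks.
Regarding all blocks as marked points, we see that this stratum is a Hurwitz
stack of the kind defined in \ref{Hurwitz}. It has $n-s'$ unordered branch
points, and dimension $n+k+s$.

The permutations which preserve each block fix the stratum pointwise. Taking
the sign-isotypic part for these permutations replaces the factor
$\CF^{\ot b}$ at a block of cardinality $b$ by $\Lambda^b\CF$. At a branch
point, this is zero or the constant sheaf $\Q$. At any other point, it is the
local system associated to $\Lambda^b\rho$, and $(\Lambda^b\rho)^G=0$ for
$b\ge1$.

Thus, the contribution of the $\Sg_m$-orbit of the stratum to the
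sign-isotypic part of \eqref{power} is a summand of a group
$$
H_{2s+i-m}(\CH_{n-s'},\Theta') ,
$$
formed with a longer list of types. If $s>0$, or if one of the original types
has mean zero, this group vanishes for large $n$ by Lemma \ref{constant}. If
$s=0$ and $i<m$, it vanishes because its degree is negative. The number of
strata does not depend on $n$, and the theorem follows from the long exact
sequences for cohomology with compact supports.
\end{proof}

\section{Cubic orders}

\subsection{The sums $S(N,m)$}
For a closed point $x$ of $\PP^1$, we write $q_x=q^{\deg x}$,
$t_x=t^{\deg x}$, and so on. The zeta function of $\PP^1$ is
$$
Z(t) = \prod_x(1-t_x)^{-1} = \frac{1}{(1-t)(1-qt)} = \sum_{j\in\Z} z_jt^j .
$$

A cubic order is a sheaf $R$ of commutative $\CO$-algebras on $\PP^1$,
locally free of rank $3$, whose generic fibre $L$ is an \'etale $K$-algebra.
Let $E=(R/\CO)^\vee$ and $\nu(R)=\deg E$, so that the discriminant of $R$ has
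degree $2\nu(R)$. By the Delone--Faddeev correspondence over a general base
(see \cite{Poonen}), the groupoid of cubic orders is equivalent to that of
pairs $(E,f)$, where $E$ is a bundle of rank $2$ and $f$ is a section of
$$
V(E) = \Sym^3E\ot(\det E)^{-1}
$$
with non-zero discriminant.

Let $\lambda_x(f)+1$ be the number of zeros of the form $f(x)$ on the
projective line over the residue field at $x$. In particular,
$\lambda_x(f)=q_x$ if $f(x)=0$. For a reduced effective divisor $D$, let
$\lambda_D=\prod_{x\in D}\lambda_x$, and define
$$
\Sigma(N,D) = \sum_{\nu(R)=N} \frac{\lambda_D(R)}{|\Aut R|} , \qquad
S(N,m) = \sum_{\deg D=m} \mu(D)\,\Sigma(N,D) .
$$

For an \'etale cubic algebra $L$, let $\nu(L)$ and $\lambda_x=\lambda_x(L)$
be the invariants of its maximal order. Then $\lambda_x$ is the trace of
Frobenius on the inertia invariants $\rho^{I_x}$, where $\rho$ is the
reflection representation of $\Sg_3$. Let $\iota_x$ be $1$ if $L$ is
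unramified at $x$, and $0$ otherwise.

For $u=0$, the following lemma is a formula of Datskovsky and Wright
\cite{DW2}. For $u=t$, it is the discriminant-reducing sieve of \cite{BST},
in the form used by Kural \cite{Kural}.

\begin{lemma} \label{Euler}
Summing over \'etale cubic algebras $L$, we have
$$
\sum_{N,m} S(N,m)t^Nu^m = Z(t)Z(qt^3) \sum_L \frac{t^{\nu(L)}}{|\Aut L|}
\prod_x \bigl( 1+(t_x-u_x)(\lambda_x+\iota_xt_x)-q_xt_x^2u_x \bigr) .
$$
\end{lemma}
\begin{proof}
An order in $L$ is given by its localizations. Fix $x$, with uniformizer
$\pi$, write $r=q_x$, and drop the subscript $x$. Let
$\alpha(t)=\sum t^{j(R)}$ and $\beta(t)=\sum\lambda(R)t^{j(R)}$, where $R$
runs over the local orders and $j(R)$ is the colength. We must calculate
$\alpha-u\beta$.

The local orders correspond to the lattices $E$ for which $f$ is integral.
Each vertex of the tree of homothety classes of lattices contains exactly one
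lattice $E$ for which $f$ is primitive. The other orders at this vertex are
given by $\pi^{-i}E$, $i\ge1$; their colength is larger by $2i$, and they
have $\lambda=r$.

Replacing a basis $e_1,e_2$ of $E$ by $e_1/\pi,e_2$ moves us to a
neighbouring vertex, and replaces the coefficients $(a,b,c,d)$ of $f$ by
$(\pi^2a,\pi b,c,d/\pi)$. Let us walk away from the maximal order. There are
three cases.
\begin{enumerate}
\item If $e_1$ does not divide $f\bmod\pi$, the colength of the primitive
order increases by $3$, and the new reduction is a multiple of $e_2^3$.
\item If $e_1$ is a simple factor, the colength increases by $1$, and the new
reduction is $e_2^2$ times a different linear form.
\item If $e_1$ is a multiple factor at the maximal order, then $d/\pi$ is a
unit, by maximality. The colength increases by $1$, and the new reduction is
a multiple of $e_2^3$.
\end{enumerate}
In each case the factor $e_2$ leads back, so no other case arises.

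The reduction at the maximal order has $\lambda+\iota$ simple linear factors.
Each begins a ray of primitive orders with $\lambda=1$, of colengths
$1,2,\dots$, and all other non-maximal primitive orders have $\lambda=0$.
Since $\lambda+(\lambda+\iota)t/(1-t)=(\lambda+\iota t)/(1-t)$, we obtain
$$
\beta = \frac{\lambda+\iota t}{1-t} + rt^2\alpha , \qquad
\alpha_0 = 1+t^3(1+r\alpha_0)
+(t-t^3)\Bigl(1+\frac{\lambda+\iota t}{1-t}\Bigr) ,
$$
where $\alpha_0=(1-t^2)\alpha$ counts the primitive orders. The solution is
$$
\alpha = \frac{1+\lambda t+\iota t^2}{(1-t)(1-rt^3)} , \qquad
\beta = \frac{\lambda+\iota t+rt^2}{(1-t)(1-rt^3)} . \qedhere
$$
\end{proof}

\subsection{Expansion of the Euler product}
Let $e\in\{0,1,2\}$ be the order of the discriminant of $L$ at $x$, and
distribute $t^{\nu(L)}$ over the product in Lemma \ref{Euler}, by multiplying
the factor at $x$ by $t_x^{e/2}$. Let
$P_x(u)=\det(1-u_x\Fr_x|\rho^{I_x})$. If $\eps$ is the sign character, this
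equals $1-\lambda_xu_x+\eps(\Fr_x)u_x^2$ for $e=0$, and $1-u_x$ for $e=1$.

The factor at $x$ is then the sum of a principal term $t_x^{e/2}P_x(u)$,
present when $e\le1$, and of the nine terms
$$
\phi_\gamma(L,x)\,q_x^{f_\gamma}\,t_x^{a_\gamma/2}\,u_x^{b_\gamma}
$$
listed below. Here $\phi_\gamma(L,x)$ vanishes unless $e$ has the value
shown, in which case it is the value of the given virtual character on
$\Fr_x$. The last row is $\eta_\gamma=a_\gamma+b_\gamma/2-f_\gamma-1$.
$$\begin{array}{c||ccccc|cc|cc}
\gamma & 1 & 2 & 3 & 4 & 5 & 6 & 7 & 8 & 9 \\ \hline
e & 0 & 0 & 0 & 0 & 0 & 1 & 1 & 2 & 2 \\
\phi & -\eps & \rho & 1 & -1 & -1 & 1 & -1 & 1 & -1 \\
a & 0 & 2 & 4 & 2 & 4 & 3 & 5 & 2 & 6 \\
b & 2 & 0 & 0 & 1 & 1 & 0 & 1 & 0 & 1 \\
f & 0 & 0 & 0 & 0 & 1 & 0 & 1 & 0 & 1 \\ \hline
\eta & 0 & 1 & 3 & 3/2 & 5/2 & 2 & 7/2 & 1 & 9/2
\end{array}$$
Up to sign, each $\phi_\gamma$ is the function attached to a type, and the
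type of $\phi_1$ has mean zero.

We expand the factor at $\infty$ completely, as a fixed linear combination of
monomials times functions $\phi_0(L,\infty)$ attached to types with
$\dim\theta_0\le2$. Given such a function, and integers $n$, $k_1,\dots,k_9$
and $l$, let
$$
\Omega = \sum_{\fa,\fb_1,\dots,\fb_9} \sum_L
\frac{\phi_0(L,\infty)}{|\Aut L|}
\prod_{\gamma=1}^9 \prod_{x\in\fb_\gamma} \phi_\gamma(L,x) \cdot
[u^l] \prod_{x\in\Aff^1\setminus\fb} P_x(u) .
$$
The outer sum is over disjoint reduced divisors on $\Aff^1$ of degrees
$n,k_1,\dots,k_9$, and $\fb=\sum\fb_\gamma$. The inner sum is over the
algebras which have $e=1$ on $\fa$, and $e=0$ on
$\Aff^1\setminus(\fa\cup\fb)$. Let $k=\sum k_\gamma$.

\begin{lemma} \label{trace}
We have $\Omega\ll C^{n+k+l}q^{n+k+(l-i_0)/2}$, where $i_0=n/14$ if $k_1>0$,
and $i_0=\min(l,n/14)$ if $k_1=0$.
\end{lemma}
\begin{proof}
Suppose that $n>0$. Then $L$ is either a field with geometric monodromy
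$G=\Sg_3$, or the product of $K$ and a quadratic field with geometric
monodromy $G=\Sg_2$. In each case, form the stack $\CH_n$ with $k_\gamma$
marked points of the type belonging to $\phi_\gamma$, restricted to $G$. The
sheaves $\Theta$ and $\VV$ are lisse $\Q_2$-sheaves on $\CH_n$ over
$\Z[1/6]$. Indeed, $\VV$ is an isotypic part of the first cohomology with
compact supports of a smooth proper curve minus a finite \'etale divisor. The
weights of $\Theta$ are $0$, and those of $\VV$ are at most $1$.

Let $\Psi$ be a representation of $\Sg_{\mathbf{k}}=\prod\Sg_{k_\gamma}$.
Push $\Psi\ot\Theta\ot\Sym^j\VV$ forward from $\CH_n/\Sg_{\mathbf{k}}$ to
$\FF(\Aff^1,n+k)/(\Sg_n\times\Sg_{\mathbf{k}})$. We obtain a lisse sheaf,
whose trace at a rational point is the sum of the traces at the covers above
it, each divided by its number of automorphisms.

The cohomology with compact supports of this sheaf has the same dimensions
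over $\overline{\F}_q$ as over $\C$. This is because $\FF(\Aff^1,n+k)$ is the
complement of a relative normal crossing divisor in a smooth projective
scheme over $\Z$ \cite{FM}, along which a lisse sheaf over $\Z[1/6]$ is tame
by Abhyankar's lemma; see Illusie \cite{Illusie}, and Proposition 7.7 of
\cite{EVW}.

Over $\C$, this cohomology is, by Poincar\'e duality, the homology of
$B_{n+k}$ in a representation of dimension at most $C^{n+k+j}\dim\Psi$. The
Fox--Neuwirth complex has at most $2^{n+k}$ cells. By Theorem
\ref{vanishing}, the cohomology in degree $2(n+k)-i$ vanishes if
$i\le n/14-5$, provided that $i<j$ or $k_1>0$. The trace formula and
Deligne's bound on weights \cite{Deligne} now show that, for $j\le l$, the
sum of the traces over the rational points is
\begin{equation} \label{weights}
\ll C^{n+k+l}\,\dim\Psi\cdot q^{n+k+(l-i_0)/2} .
\end{equation}
Here we used that $j-\min(j,n/14)$ is a non-decreasing function of $j$.

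The factor $\prod_{x\in\fb_\gamma}(-1)$ is $(-1)^{k_\gamma}$ times the trace
of Frobenius on the sign representation of $\Sg_{k_\gamma}$, so the signs in
the table may be absorbed into $\Psi$. If $G=\Sg_3$, we have
$$
\prod_{x\in\Aff^1\setminus\fb} P_x(u) = \det(1-u\Fr|\VV)^{-1}
= \sum_{j\ge0} u^j\Tr(\Fr|\Sym^j\VV) ,
$$
and \eqref{weights} applies with $j=l$. If $G=\Sg_2$, the right-hand side
must be multiplied by $\prod_{x\in\Aff^1\setminus\fb}(1-u_x)$. This equals
$(1-qu)\det(1-u\Fr|\Q^k)^{-1}$, where $\Q^k$ is the permutation
representation of $\Sg_{\mathbf{k}}$. We absorb the representations
$\Sym^s\Q^k$, $s\le l$, whose dimensions are at most $2^{k+l}$, into $\Psi$,
and apply \eqref{weights} again.

If $n=0$, then $i_0=0$ and we estimate trivially. There are at most $q^k$
choices of divisors, and for each of them $\sum1/|\Aut L|\le6^k$. The product
of the $P_x(u)$ is $\det(1-u\Fr|H^2_c)/\det(1-u\Fr|H^1_c)$, for the
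cohomology of $\rho$ on $\Aff^1\setminus\fb$. Since $\dim H_c^2\le2$ and
$\dim H^1_c\le2k$, its coefficient of $u^l$ is $O(C^{k+l}q^{l/2})$.
\end{proof}

\begin{proposition} \label{first}
$S(N,m) \ll C^{N+m}\bigl(q^{2N}+q^{27N/14+m/2}\bigr)$.
\end{proposition}
\begin{proof}
First omit the factor $Z(t)Z(qt^3)$ in Lemma \ref{Euler}. The coefficient of
$t^Nu^m$ is then a linear combination, with coefficients $O(1)$, of
$O(C^{N+m})$ terms $q^{\sum f_\gamma k_\gamma}\Omega$, in which
$$
2N = n+\sum a_\gamma k_\gamma+O(1) , \qquad
m = l+\sum b_\gamma k_\gamma+O(1) .
$$
By Lemma \ref{trace}, each term is $O(C^{N+m}q^{2N+m/2-\kappa})$, where
$\kappa=i_0/2+\sum\eta_\gamma k_\gamma$.

The table shows that $\eta_\gamma\ge a_\gamma/2$ for all $\gamma$, and that
$\eta_\gamma\ge b_\gamma$ for $\gamma\ne1$. If $i_0=n/14$, it follows that
$\kappa\ge N/14-O(1)$. Otherwise $k_1=0$ and $i_0=l$, and then
$\kappa\ge m/2-O(1)$. This gives the stated bound. It is preserved on
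multiplying by $Z(t)Z(qt^3)$, whose coefficient of $t^j$ is $O(q^j)$.
\end{proof}

\section{Poisson summation}

In this section, we estimate $S(N,m)$ for small $m$. No topology is needed,
and this estimate alone does not take us beyond the exponent $1/2$ of
Ahlquist \cite{Ahlquist2}.

\subsection{Dual forms}
Fix a reduced divisor $D$ of degree $m$, and let $\omega=\CO(-2)$ be the
canonical bundle. A section $\xi$ of $V(E)^\vee\ot\omega(D)$ is a symmetric
trilinear form on $E$ with values in $\det E\ot\omega(D)$. Its Hessian is the
quadratic form $h(v)=-\det\xi(v,\cdot,\cdot)$. If $\xi$ takes the values
$\xi_0,\dots,\xi_3$ on $e_1^3,e_1^2e_2,e_1e_2^2,e_2^3$, then
$$
h(v_1e_1+v_2e_2) = (\xi_1^2-\xi_0\xi_2)v_1^2 + (\xi_1\xi_2-\xi_0\xi_3)v_1v_2
+ (\xi_2^2-\xi_1\xi_3)v_2^2 .
$$
Up to sign, these coefficients are the minors of the map
$\Sym^2E\to E^\vee$ defined locally by $\xi$.

We call $f$ degenerate if its discriminant vanishes, and $\xi$ degenerate if
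the discriminant of $h$ vanishes. Over a field, $h=0$ if and only if $\xi$ is
a multiple of the cube of a linear form. Similarly, $h$ is a non-zero
multiple of $v_2^2$ if and only if $\xi_0=\xi_1=0$ and $\xi_2\ne0$. Thus, a
non-zero $\xi$ is degenerate if and only if $\xi(E_1,E_1,\cdot)=0$ for some
line subbundle $E_1\subset E$, which is then unique. Likewise, a non-zero $f$
is degenerate if and only if it lies in the subbundle
$V_2=E_1^2E\ot(\det E)^{-1}$ of $V(E)$, for a unique $E_1$.

Let $\Sigma^*(N,D)$ be the sum of $1/|\Aut(E,\xi)|$ over the pairs $(E,\xi)$
with $\deg E=N$, such that $\xi$ is non-degenerate and $h$ vanishes on $D$.
For $i\in\Z/3$, define $w_i$ by
$$
w_0=2q^2+q , \qquad w_1=q^{4/3}(q+2) , \qquad w_2=q^{2/3}(q^2+q+1) .
$$
The following is a form of Shintani's functional equation \cite{Shintani}.
For the Fourier transform of $\lambda_x$, compare Taniguchi and Thorne
\cite{TTorbital}.

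\begin{proposition} \label{functional}
We have $\Sigma(N,D)=\Pi(N,m)+q^{2N+4-m}\,\Sigma^*(N,D)$, where
$$
\Pi(N,m) = \frac{(q^{2N+4-m}-1)(q^m+1) - q^{(5N-m+5)/3}w_{N+m+1}
+ q^{(N+m)/3-1}w_{-N-m}}{(q-1)^2(q^2-1)} .
$$
\end{proposition}
\begin{proof}
Let $\psi$ be a non-trivial additive character of the residue field at $x$.
The locus $h=0$ in the dual of the fibre of $V(E)$ is a union of $q_x+1$
lines, one for each point at which $f(x)$ may be evaluated. Hence
$$
\sum_{h(\xi)=0}\psi\langle\xi,f\rangle
= 1+q_x(\lambda_x(f)+1)-(q_x+1) = q_x\lambda_x(f) .
$$
By Serre duality, the restrictions to $D$ of the sections of $V(E)$ and of
$V(E)^\vee\ot\omega(D)$ are orthogonal complements under the residue pairing,
and the second restriction map has kernel of dimension $h^1(V(E))$. Since
$\chi(V(E))=2N+4$, we obtain
\begin{equation} \label{Poisson}
\sum_{f\in H^0(V(E))}\lambda_D(f) = q^{2N+4-m}\,\#\{\xi\mid h|_D=0\} .
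\end{equation}

We now count the non-zero degenerate forms. Let $P(a)$ and $P^*(a)$ be the
contributions to the two sides of \eqref{Poisson} of those with $\deg E_1=a$,
summed over $E$ with weight $1/|\Aut E|$. Write $E_2=E/E_1$. The pair
$(E_1,E_2)$ has $(q-1)^2$ automorphisms, and the groupoid of extensions of
$E_2$ by $E_1$ has mass $q^{-\chi(E_1E_2^{-1})}=q^{N-2a-1}$.

The bundle $V_2$ is an extension of $E_1$ by $E_1^2E_2^{-1}$. A section of
$E_1^2E_2^{-1}$ has $\lambda_D=q^m$ if it vanishes on $D$, and $\lambda_D=0$
otherwise. Next, fix a non-zero section $s$ of $E_1$. A local change of
splitting of $E$ changes a lift of $s$ to $V_2$ by an arbitrary multiple of
$s$. Therefore the groupoid of extensions together with a lift of $s$ is
equivalent to the set of the $q^a$ sections of $E_1^2E_2^{-1}$ over the
divisor of $s$. The mean of $\lambda_D$ on this set is $1$. Thus,
$$
(q-1)P(a) = z_aq^a + q^{m+N-2a-1}z_{3a-N-m} .
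$$

On the dual side, $\xi$ factors through $V(E)/V_2$, which is an extension of
$E_2^2E_1^{-1}$ by $E_2$. The Hessian vanishes on $D$ if and only if the
restriction $s\in H^0(E_2^{-1}\ot\omega(D))$ of $\xi$ to $E_2$ does. A local
change of splitting changes a lift of $s$ by an arbitrary multiple of $3s$,
and $3$ is invertible. Treating the cases $s\ne0$ and $s=0$ as before, we
find that
$$
(q-1)P^*(a) = q^{2N+4-m}\bigl( z_{a-N-2}\,q^{a-N-2+m}
+ q^{N-2a-1}z_{3a-2N+m-2} \bigr) .
$$

Now sum \eqref{Poisson}, with weight $1/|\Aut E|$, over the bundles $E$ of
degree $N$ whose line subbundles have degree at most $T$. The degree $a$ of a
subbundle $E_1$ which occurs above is bounded below, and any other line
subbundle of $E$ has degree at most $N-a$. So for large $T$, the non-zero
degenerate forms included in the sum are exactly those with $a\le T$. All
non-degenerate forms are included, since every form on a sufficiently
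unstable bundle is degenerate. Summing over the bundles
$\CO(a)\oplus\CO(N-a)$, we find that $\sum_E1/|\Aut E|=Z(q)/(q-1)$. Letting
$T\to\infty$, we obtain
$$
\Sigma(N,D)-q^{2N+4-m}\Sigma^*(N,D) = \frac{(q^{2N+4-m}-q^m)Z(q)}{q-1}
+ \sum_a \bigl( P^*(a)-P(a) \bigr) ,
$$
and the series on the right converges.

For large $a$, each of the four terms of $P^*(a)-P(a)$ is a linear
combination of $q^{2a}$, $q^a$ and $q^{-2a}$. Its generating function is
therefore rational and regular at $1$, and we may sum the four terms
separately, by analytic continuation. The first terms of $(q-1)P$ and
$(q-1)P^*$ give $Z(q)$ and $q^{2N+4}Z(q)$. For the second terms, we use the
identity
$$
Z(t)=\frac{(1+t+t^2)(1+qt+q^2t^2)}{(1-t^3)(1-q^3t^3)} ,
$$
which shows that the rational function $\sum_{j\equiv i\,(3)}z_jt^j$ takes
the value $-Z(q)w_i$ at $t=q^{-2/3}$. They give
$-Z(q)q^{(N+m)/3-1}w_{-N-m}$ and $-Z(q)q^{(5N-m+5)/3}w_{N+m+1}$ respectively.
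Since $Z(q)^{-1}=(q-1)(q^2-1)$, the formula follows.
\end{proof}

For example, $\Pi(0,m)$ equals $1$, $0$ and $1$ for $m=0$, $1$ and $2$. These
are the means of $\lambda_D$ over the unramified triple covers of $\PP^1$.

\subsection{Quadratic orders}
We next describe the dual forms in terms of quadratic orders. This
description goes back to Eisenstein; see Nakagawa \cite{Nakagawa} and
Bhargava \cite{Bhargava}.

A quadratic order $\CQ$ on $\PP^1$, with \'etale generic fibre, has the form
$\CO\oplus\CO(-\nu)$, and is determined by its discriminant $\Delta$, a
non-zero section of $\CO(2\nu)$. If $E$ is an invertible $\CQ$-module, its
norm is the line bundle $\Nm E=\det E\ot(\det\CQ)^{-1}$ on $\PP^1$. Define
the invertible $\CQ$-module
$$
\varphi(E) = E^{-3}\ot\Nm E ,
$$
where the power is taken over $\CQ$.

\begin{lemma} \label{Eisenstein}
The groupoid of non-degenerate pairs $(E,\xi)$ is equivalent to that of
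triples $(\CQ,E,\delta)$, where $\delta$ is a generically invertible section
of $\varphi(E)\ot\omega(D)$. If $\fa$ is the divisor of $\delta$, then $h$
vanishes on $D$ if and only if $D\le\Nm\fa$, and
$$
\nu+\deg(\Nm\fa-D) = m-\deg E-4 .
$$
\end{lemma}
\begin{proof}
Let $\CQ\subset\End(E)$ be the sheaf of endomorphisms $g$ such that
$\xi(gv,v',v'')=\xi(v,gv',v'')$. This condition says that
$ge_1\cdot e_2-e_1\cdot ge_2$ lies in the kernel of $\Sym^2E\to E^\vee$,
which has rank $1$ since $h\ne0$. The map
$g\mapsto ge_1\cdot e_2-e_1\cdot ge_2$ is locally an isomorphism from
$\End(E)/\CO$ to $\Sym^2E$. So $\CQ$ is a subbundle of rank $2$, locally of
the form $\CO\oplus\CO g$, and it is a commutative algebra by the
Cayley--Hamilton theorem. As $g$ is nowhere scalar, it has a cyclic vector,
and $E$ is an invertible $\CQ$-module.

The form $\xi$ factors through the third tensor power of $E$ over $\CQ$. The
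pairing $(v,v')\mapsto1\wedge vv'$ from $\CQ\times\CQ$ to $\det\CQ$ is
perfect. Hence $\xi(v,v',v'')=1\wedge\delta vv'v''$ for a unique section
$\delta$ of $\varphi(E)\ot\omega(D)$. Taking determinants, we obtain
$$
h(v)=\Nm(\delta)\Nm(v) .
$$
Thus, $\xi$ is non-degenerate if and only if $\delta$ is generically
invertible and $\CQ$ is generically \'etale. Conversely, a triple defines a
form $\xi$ by the same formula, and we recover $\CQ=\End_\CQ(E)$ from it.

The norm form vanishes identically on no fibre, so the divisor of zeros of
$h$ is $\Nm\fa$. Its degree is $2(m-2)-\deg\Nm E$, and
$\deg\Nm E=\deg E+\nu$.
\end{proof}

Define $\mu_m$ by $\sum\mu_mu^m=Z(u)^{-1}=(1-u)(1-qu)$.

\begin{proposition} \label{second}
For $N\ge0$, we have $S(N,m)=\mu_m\Pi(N,m)+O(C^mq^{3m/2})$.
\end{proposition}
\begin{proof}
Let $N'=m-N-4$. By Proposition \ref{functional}, it suffices to show that
\begin{equation} \label{dual}
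\sum_{\deg D=m}\mu(D)\Sigma^*(N,D) \ll C^mq^{2N'+m/2} .
\end{equation}

Fix a quadratic order $\CQ$ with $\nu\le N'$. The endomorphism $\varphi$ of
the finitely generated group $\Pic\CQ$ acts by inversion on the classes
pulled back from $\PP^1$. These classes therefore vanish in $\coker\varphi$,
which is killed by $3$. Since $\Nm\varphi(E)=(\Nm E)^{-1}$, the kernel of
$\varphi$ is also killed by $3$. The generalized Jacobian of $\CQ$ has
dimension at most $\nu$, so $|\ker\varphi|\le9^\nu$.

For a given effective Cartier divisor $\fa$, the groupoid of pairs
$(E,\delta)$ with divisor $\fa$ has mass equal to the number of classes
$E\in\Pic\CQ$ such that $\varphi(E)\ot\omega(D)\cong\CO(\fa)$. This number is
$|\ker\varphi|$ times the mean of $\chi(\fa)$ over the characters $\chi$ of
$\coker\varphi$. By Lemma \ref{Eisenstein}, the contribution of $\CQ$ to
\eqref{dual} is thus at most $9^\nu\max_\chi|[u^mv^{N'-\nu}]\CE_\chi|$, where
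\begin{align*}
\CE_\chi &= \sum_\fa\sum_{D\le\Nm\fa} \mu(D)\chi(\fa)
u^{\deg D}v^{\deg(\Nm\fa-D)} \\
&= \prod_x \Bigl( 1+\sum_{j\ge1}a_j(x)\bigl(v_x^j-u_xv_x^{j-1}\bigr) \Bigr) ,
\qquad a_j(x)=\sum_{\Nm\fa=jx}\chi(\fa) .
\end{align*}

We estimate $\CE_\chi$ for $|u|\le q^{-1/2}/2$ and $|v|\le q^{-2}$. Counting
maximal ideals and sublattices, we have $|a_1(x)|\le2$ and
$|a_j(x)|\le2q_x^j$. So each factor is bounded by an absolute constant, and
the zeros of $\Delta$ together contribute at most $C^\nu$.

At the other points, $|a_j(x)|\le j+1$, and the factor equals
$$
\bigl(1+O(|u_x|^2+q_x^{-2})\bigr) \prod_{y|x}\bigl(1-\chi(y)u^{\deg y}\bigr) ,
$$
with an absolute implied constant. The product over $x$ of the first factors
converges absolutely, and is bounded. The product of the second factors is
$L(u,\chi)^{-1}$, where we regard $\chi$, by class field theory, as a tame
local system of rank $1$ on the \'etale double cover of
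$\PP^1\setminus\{\Delta=0\}$. The groups $H^0_c$, $H^1_c$ and $H^2_c$ of this
local system have dimensions at most $2$, $4\nu$ and $2$. By the Riemann
hypothesis for curves, $L(u,\chi)^{-1}$ is holomorphic and $O(2^{4\nu})$ on
our disc.

Cauchy's estimate now bounds the contribution of $\CQ$ by
$O(C^{\nu+m}q^{m/2+2(N'-\nu)})$. There are fewer than $q^{2\nu+1}$ quadratic
orders for each $\nu$, and $\nu\le m$. This proves \eqref{dual}.
\end{proof}

\section{The main result}

The theorem of the introduction follows from the next statement, on taking
$q$ so large that $C\le q^{2/164-2/200}$.

\begin{theorem} \label{MAIN}
There is an absolute constant $C$ such that for every $q$ prime to $6$,
$$
\CN(d) = c_1X-c_2(d)X^{5/6} + O\bigl(C^dX^{1/2-1/164}\bigr) .
$$
\end{theorem}
\begin{proof}
Let $T_d=\sum_{N+m=d}S(N,m)$. Setting $u=t$ in Lemma \ref{Euler}, we see that
$$
\sum_L \frac{t^{\nu(L)}}{|\Aut L|} = (1-t)(1-qt)\sum_dT_dt^d .
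$$
Suppose that $d\ge2$. The algebras with $\nu(L)=d$ which are not fields are
the products of $K$ with a quadratic field. Their total weight is the number
$(1-q^{-2})q^{2d}$ of reduced divisors of degree $2d$. Hence
\begin{equation} \label{difference}
\CN(d) = T_d-(q+1)T_{d-1}+qT_{d-2}-(1-q^{-2})q^{2d} .
\end{equation}

To estimate $T_d$, we use Proposition \ref{second} when $m\le27d/41$, in
which case $3m/2\le81d/82$. For the remaining terms, $N<14d/41$, and we use
Proposition \ref{first}. Here $2N<81d/82$, and
$$
\frac{27N}{14}+\frac{m}{2} = \frac{d}{2}+\frac{10N}{7} < \frac{81d}{82} .
$$
Since $\mu_m=0$ for $m>2$, we obtain
\begin{align*}
T_d &= \sum_{m=0}^2\mu_m\Pi(d-m,m) + O\bigl(C^dq^{81d/82}\bigr) \\
&= \frac{q^{2d+1}}{q-1} + \frac{(q^3-1)q^{2d-1}}{(q-1)^2}
- \frac{q^{(5d-4)/3}w_{d+1}}{q-1} + O\bigl(C^dq^{81d/82}\bigr) ,
\end{align*}
and $q^{81d/82}=X^{1/2-1/164}$.

We substitute this into \eqref{difference}. The first term cancels the
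contribution of the quadratic fields, and the second gives $c_1X$. The third
gives $-c_2(d)X^{5/6}$, because
$$
w_{d+1}-(q+1)q^{-5/3}w_d+q^{-7/3}w_{d-1} = \begin{cases}
q^{-5/3}(q^2-1)^2 , & d\equiv0\pmod3 , \\
q^{-4/3}(q^2-1)^2 , & d\equiv1\pmod3 , \\
q^{-1}(q-1)(q^2-1) , & d\equiv2\pmod3 .
\end{cases} \qedhere
$$
\end{proof}

The saving $1/164$ comes from the slope in Proposition \ref{stability}, which
we have not tried to optimize. As an illustration, take $d=7$, where the
extensions are trigonal curves of genus $5$. Wennink's count \cite{Wennink}
gives
$$
\CN(7) = (q^3-q)(q^{11}+q^{10}-q^8+1) = c_1X-c_2(7)X^{5/6}+(q^3-q) .
$$

\section{Cyclic extensions}

Let $\CN_{\mathrm{cyc}}(d)$ be the number of cyclic cubic extensions of $K$
with $\nu(L)=d$. These have weight $1/3$ in $\CN(d)$, while the non-Galois
extensions have weight $1$. We recall how they are counted by class field
theory.

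The conductor of a cyclic cubic extension is a reduced divisor $D$ of degree
$d$. For $d>0$, the ray class group modulo $D$ is isomorphic to
$\Z\times H^0(\CO_D)^\times/\F_q^\times$, and each extension corresponds to
two primitive cubic characters of this group. For roots of unity $\zeta$ and
$\zeta'$, let
$$
\Phi_{\zeta,\zeta'}(u) =
\prod_x\bigl(1+(\zeta^{\deg x}+{\zeta'}^{\deg x})u_x\bigr) .
$$
This is the product of $Z(\zeta u)Z(\zeta'u)$ and an Euler product which
converges absolutely for $|u|<q^{-1/2}$.

If $q\equiv2\pmod3$, only the residue fields of even degree have non-trivial
cubic characters, and these are trivial on $\F_q^\times$. So
$2\CN_{\mathrm{cyc}}(d)$ is the coefficient of $u^d$ in $3\Phi_{1,-1}(u)$.
This is an even function, with simple poles at $\pm1/q$.

If $q\equiv1\pmod3$, we impose triviality on $\F_q^\times$ by averaging over
$\F_q^\times$ modulo cubes. We find that $2\CN_{\mathrm{cyc}}(d)$ is the
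coefficient of $u^d$ in $\sum_{\zeta^3=1}\Phi_{\zeta,\zeta^{-1}}(u)$. This
has a double pole at $1/q$, and simple poles at $\zeta/q$ for $\zeta\ne1$.

In both cases, Cauchy's formula gives
$$
\CN_{\mathrm{cyc}}(d) = c_3(d)X^{1/2}+O(X^{1/3}) .
$$
If $q\equiv2\pmod3$, then $c_3(d)$ is a positive constant for even $d$, and
zero for odd $d$. If $q\equiv1\pmod3$, it is the sum of a positive multiple
of $d$ and a function of $d\bmod3$. Together with Theorem \ref{MAIN}, this
gives the third term.

\begin{corollary}
Let $q\ge q_0$ be prime to $6$. The number of isomorphism classes of cubic
field extensions of $K$ whose discriminant has norm $X=q^{2d}$ is
$$
c_1X-c_2(d)X^{5/6}+\tfrac23\,c_3(d)X^{1/2}+O\bigl(X^{1/2-1/200}\bigr) ,
$$
and the number of those which are not Galois is
$$
c_1X-c_2(d)X^{5/6}-\tfrac13\,c_3(d)X^{1/2}+O\bigl(X^{1/2-1/200}\bigr) .
$$
\end{corollary}

\end{document}
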